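\documentclass[a4paper,12pt]{article}
\usepackage[english]{babel}
\usepackage[T1]{fontenc}
\usepackage{enumerate}
\usepackage{amsmath,amssymb,amsthm}

\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\def\R{\mathbb{R}}
\def\E{\mathbb{E}}
\def\P{\mathbb{P}}
\def\cL{\mathcal{L}}
\def\cH{\mathcal{H}}
\def\e{\varepsilon}
\def\1{\mathbf{1}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\spt}{spt}

\title{Brownian motion without birth on an arbitrary Brakke flow of hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Combining a Cordes type estimate with compensated compactness, we show that every integral Brakke flow of hypersurfaces of $\R^{n+1}$ with bounded area ratios carries exactly one backward Brownian motion. Nothing is assumed about singularities or multiplicities. The process starts from every point of the flow, has a Gaussian upper bound, and depends continuously on the flow. This classifies the processes without birth at any time. The same tools give a sharp strong maximum principle: two Brakke flows which meet do so on a set of positive $(n+1)$-dimensional parabolic measure. This is the parabolic form of a theorem of Ilmanen and Wickramasekera. When the singular set has measure zero in this sense, we also show that the martingale of Soner and Touzi is unique in law, and we describe the solutions of the conjugate heat equation without initial condition.
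\end{abstract}

\section{Brakke flows and first properties}

Let $n\ge1$ and $m=n+1$. Let $U$ be an open subset of $\R^m$ and $J$ an open interval. For matrices we write $A:B=\tr(A^{\top}B)$ and $|A|^2=A:A$. An integral Brakke flow of hypersurfaces in $U\times J$, or simply a \emph{flow}, is a family $(\mu_t)_{t\in J}$ of Radon measures on $U$ with the following two properties.
\begin{itemize}
\item For almost every $t$, $\mu_t$ is the weight of an integral $n$-varifold with a mean curvature vector $H$. That is, if $\Pi$ is the orthogonal projection on the tangent plane,
\begin{equation}\label{first}
\int \Pi:DY\,d\mu_t=-\int H\cdot Y\,d\mu_t,\qquad Y\in C^1_c(U,\R^m).
\end{equation}
\item The function $1+|H|^2$ is locally integrable for $\mu=\mu_t\,dt$, and for all $s<t$ in $J$ and all $w\ge0$ in $C^1_c(U\times[s,t])$,
\begin{equation}\label{brakke}
\int w\,d\mu_t-\int w\,d\mu_s\le\int_s^t\!\!\int\big(\partial_tw+\nabla w\cdot H-w|H|^2\big)\,d\mu_r\,dr .
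\end{equation}
\end{itemize}
We write $\Pi=I-N$, where $N=\nu\otimes\nu$ and $\nu$ is a unit normal. We fix a Borel version of $N$ which is a projection of rank one at every point. Let $K\subset U\times J$ be the support of $\mu$, and let $K_t$ be its slice at time $t$. For $z=(x_0,t_0)$ and $t<t_0$ put
$$\Phi_z(x,t)=\big(4\pi(t_0-t)\big)^{-n/2}\exp\Big(-\frac{|x-x_0|^2}{4(t_0-t)}\Big).$$
We will use three classical facts (see \cite{Brakke,Ilm94,Tonegawa,Whi97}).
\begin{enumerate}[(F1)]
\item $\Pi H=0$, $\mu$-almost everywhere.
\item If $B$ is a ball with $\overline B\subset U$, and $t$ stays in a compact subset of $J$, there is a constant $\Lambda$ such that
\begin{equation}\label{area}
\mu_t\big(B\cap B_r(x)\big)\le\Lambda r^n\qquad\text{for all } x \text{ and all } r>0 .
\end{equation}
\item We have $\spt\mu_t\subset K_t$ for all $t$. The Gaussian density $\Theta(z)=\lim_{t\uparrow t_0}\int\zeta\,\Phi_z\,d\mu_t$, where $\zeta$ is a cut-off equal to $1$ near $x_0$, exists, and $\Theta\ge1$ on $K$.
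\end{enumerate}
The flow is called \emph{global} if $U=\R^m$ and (\ref{area}) holds with $B=\R^m$ for all $t\in J$. Flows starting from a closed smooth hypersurface are global, and so are their blow-ups. A smooth closed embedded flow on $]0,T[$ becomes a global flow on $]0,\infty[$ if we put $\mu_t=0$ for $t\ge T$.

Let $Q_r(z)=B_r(x_0)\times\,]t_0-r^2,t_0+r^2[$. A set $Z$ is \emph{negligible} if its parabolic Hausdorff measure $\cH^{n+1}_{par}(Z)$ is zero, that is, if it can be covered by cylinders $Q_{r_j}(z_j)$ with $\sum r_j^{n+1}$ arbitrarily small. Slicing such coverings shows that $\cH^{n-1}(Z_t)=0$ for almost every $t$. A point of $K$ is \emph{regular} if, near this point, $\mu_t$ is a constant positive integer multiple of the area measure of a smooth embedded mean curvature flow. The other points of $K$ form the \emph{singular set}.

The heat operator of the flow acts on functions of $(x,t)\in\R^m\times J$ by
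$$\cL w=\partial_tw-\Pi:D^2w .$$
A \emph{test function} on $[s,t]$ is a map from $[s,t]$ to the Schwartz space of $\R^m$ which is Lipschitz for each seminorm. The next lemma is known (\cite{Hui90,Ecker}); we give its short proof.

\begin{lemma}
Let $w\ge0$ be a test function on $[s,t]$. If the flow is not global, suppose that $w$ vanishes outside a compact subset of $U$. Then
\begin{equation}\label{linear}
\int w\,d\mu_t-\int w\,d\mu_s\le\int_s^t\!\!\int\big(\cL w-w|H|^2\big)\,d\mu_r\,dr,
\end{equation}
and for $z=(x_0,t_0)$ with $t_0>t$,
\begin{equation}\label{huisken}
\int w\,\Phi_z\,d\mu_t-\int w\,\Phi_z\,d\mu_s\le\int_s^t\!\!\int\Phi_z\,\cL w\,d\mu_r\,dr .
\end{equation}
\end{lemma}

\begin{proof}
After a cut-off in $x$ and a convolution in $t$, we may suppose that $w$ is smooth with compact support. Then (\ref{linear}) follows from (\ref{brakke}), and from (\ref{first}) with $Y=\nabla w$.

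Write $\Phi=\Phi_z$. Apply (\ref{brakke}) to $w\Phi$, and add (\ref{first}) with $Y=w\nabla\Phi-\Phi\nabla w$. The integrand becomes
$$\Phi\,\cL w+w\big(\partial_t\Phi+\Pi:D^2\Phi+2H\cdot\nabla\Phi-\Phi|H|^2\big).$$
We have $\partial_t\Phi+\Pi:D^2\Phi=-|N\nabla\Phi|^2/\Phi$. By (F1), the last bracket is therefore $-\Phi\,|H-N\nabla\Phi/\Phi|^2\le0$.
\end{proof}

Our processes are indexed by the time of the flow, and they run towards the past. The words ``Markov'' and ``martingale'' always refer to decreasing time. Let $X$ be the canonical process on $\Omega=C(J,\R^m)$, with the filtration $\mathcal F_s=\sigma(X_r,\ r\ge s)$. For a family of laws $\P_{x,t}$ on $\Omega$ we write $P_{t,s}f(x)=\E_{x,t}[f(X_s)]$.

\begin{definition}\label{def}
A Brownian motion on a global flow is a family $(\P_z)_{z\in K}$ of probability measures on $\Omega$ such that:
\begin{enumerate}[(B1)]
\item under $\P_{x,t}$ we have $X_r=x$ for $r\ge t$, and $(X_s)_{s\le t}$ is a Markov process with transitions $P_{r,s}$, such that $X_s\in K_s$;
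\item under $\P_{x,t}$, for every $f\in C_c^\infty(\R^m)$, the process
$$f(X_s)-\int_s^t\Pi(X_r,r):D^2f(X_r)\,dr,\qquad s\le t,$$
is a martingale;
\item the map $z\mapsto\P_z$ is weakly continuous on $K$;
\item $\int P_{t,s}f\,d\mu_t\le\int f\,d\mu_s$ for all $s<t$ and all Borel $f\ge0$.
\end{enumerate}
\end{definition}

Condition (B2) says that $X$ is a martingale in $\R^m$ with $d\langle X\rangle=2\Pi\,|ds|$. For a smooth flow, this is the image in $\R^m$ of the Brownian motion of the time-reversed induced metrics \cite{ACT,Cou}, with generator $\Delta$. Conditions (B3) and (B4) then hold automatically.

We will prove that every global flow has exactly one Brownian motion (Theorem \ref{main}), and deduce the classification of the processes without birth (Theorem \ref{birth}). The strong maximum principle (Theorem \ref{smp}) and the other applications are in the last section.

\begin{remark}
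In \cite{Cou}, Coulibaly-Pasquier builds a Brownian motion issued from the explosion time of a strictly convex hypersurface, and shows that it is unique in law. This process is related to the circular Brownian motions of \cite{ES,Arn}. The proof uses the convergence to a round sphere \cite{Hui84} and a mirror coupling, and weak solutions are left aside. Soner and Touzi \cite{ST} describe the level set flow, also after singularities, by the existence of a controlled martingale. Neel \cite{Neel} studies an extrinsic coupling of Brownian motions on smooth minimal surfaces. For the Ricci flow, Bamler \cite{Bamler} shows that conjugate heat kernels pass to singular limits; Theorem \ref{main} is a counterpart of this for the mean curvature flow. The difficulty here is that the coefficient $\Pi$ is degenerate and only measurable, and no curvature bound is available. We will not use any regularity theorem for the flow.
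\end{remark}

\begin{remark}
Both (B3) and (B4) are needed for uniqueness. Take two static lines which cross in the plane. The process which stays on its own line satisfies everything except (B3). Consider also the Walsh Brownian motion which chooses the four half-lines with probabilities $\frac p2,\frac{1-p}2,\frac p2,\frac{1-p}2$. It satisfies (B1)--(B3), but it satisfies (B4) only for $p=\frac12$.

Codimension one is needed for existence. On two planes of $\R^4$ which meet at one point, a process started elsewhere never changes plane, so (B3) cannot hold at that point.
\end{remark}

\section{Regularization and tightness}

In this section we replace $\Pi$ by a smooth elliptic matrix defined on all of $\R^m$. We show that the corresponding diffusions form a relatively compact family, and we give a criterion to identify the limits.

Here and in the next section, $B$ is either $\R^m$ (for a global flow) or a ball with $\overline B\subset U$. We suppose that (\ref{area}) holds for all $t\in J$, and $\mu_t$ stands for its restriction to $B$. Let $\eta\ge0$ be an even function in $C_c^\infty(B_1)$ with integral $1$, and let $\eta_\e=\e^{-m}\eta(\cdot/\e)$ for $0<\e<1$. With convolutions in the space variable, define
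$$\rho_\e=\eta_\e*\mu_t,\qquad T_\e=\eta_\e*(\Pi\mu_t),\qquad a_\e=\frac{T_\e+\e\frac nm I}{\rho_\e+\e},\qquad N_\e=I-a_\e .$$
The matrix $N_\e$ is nonnegative with trace $1$, hence $|N_\e|\le1$. For fixed $\e$, the matrix $a_\e$ is uniformly elliptic and measurable in $t$, and all its derivatives in $x$ are bounded. Let $\P^\e_{x,t}$, for $(x,t)\in\R^m\times J$, be the law of the backward diffusion with generator $a_\e:D^2$ which starts from $x$ at time $t$ (see \cite{SV}).

Given $s\in J$ and $f\in C^\infty_c(\R^m)$, we put, for $t\ge s$,
\begin{equation}\label{ue}
u_\e(x,t)=P^\e_{t,s}f(x),\qquad \varphi_\e=\eta_\e*u_\e,\qquad S_\e=|D^2u_\e|^2-(N_\e:D^2u_\e)^2\ge0 .
\end{equation}
The function $u_\e$ solves $\partial_tu_\e=a_\e:D^2u_\e$ with $u_\e(\cdot,s)=f$. By the usual energy estimates with polynomial weights, it is a test function on each $[s,t]$.

For every continuous martingale which starts from $x$ at time $t$ and satisfies $d\langle X\rangle\le2I\,|ds|$, we have
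\begin{equation}\label{tail}
\E|X_r-X_s|^4\le C_0|r-s|^2,\qquad \P(|X_s-x|\ge R)\le2m\,e^{-R^2/(4m(t-s))}.
\end{equation}
In particular $|u_\e|+|\varphi_\e|\le Ce^{-|x|}$ on bounded time intervals, uniformly in $\e$. Throughout, $C_0$ denotes a large constant which depends only on $n$.

\begin{remark}
The inequality $|I-a_\e|\le1$ is the limit case of the condition of Cordes \cite{Cordes}. It gives no bound on $D^2u_\e$, but it gives one on $S_\e$. Below we integrate over $\R^{n+1}$ against the $n$-dimensional kernel $\Phi_z$, as Ilmanen does for the Allen--Cahn equation \cite{Ilm93}. The exponent $\frac12$ which comes out may be compared with the eigenvalue bound of Choi and Wang \cite{CW}.
\end{remark}

\begin{lemma}\label{cordes}
For all $t>s$,
\begin{equation}\label{slack}
\int_s^t\!\!\int S_\e\,dx\,dr\le\int|\nabla f|^2dx .
\end{equation}
Moreover, if $t,t'\in[s,s+\tau]$ and $d=|x-x'|+|t-t'|^{1/2}$, then
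\begin{equation}\label{holder}
|P^\e_{t,s}f(x)-P^\e_{t',s}f(x')|\le C_0\|\nabla f\|_\infty\big(d+\tau^{1/4}d^{1/2}\big).
\end{equation}
\end{lemma}

\begin{proof}
Write $u=u_\e$ and $F=\partial_tu-\Delta u=-N_\e:D^2u$. Since $\int(\Delta u)^2=\int|D^2u|^2$, we have
$$\frac d{dt}\int|\nabla u|^2=-2\int\partial_tu\,\Delta u=\int F^2-(\partial_tu)^2-|D^2u|^2\le-\int S_\e .$$
This gives (\ref{slack}).

Now let $\Phi=\Phi_{(x_0,t_0)}$, $\theta=t_0-t$, and $\mathcal Ou=\Delta u-\frac{(x-x_0)\cdot\nabla u}{2\theta}$. The operator $\mathcal O$ is symmetric for $\Phi\,dx$. We have the following two identities, the second being the Bochner formula:
$$\partial_t\Phi+\Delta\Phi=-\frac{\Phi}{2\theta},\qquad \int(\mathcal Ou)^2\Phi=\int\Big(|D^2u|^2+\frac{|\nabla u|^2}{2\theta}\Big)\Phi .$$
Hence
\begin{align*}
\frac d{dt}\int|\nabla u|^2\Phi&=\int\Big(2\nabla u\cdot\nabla F-2|D^2u|^2-\frac{|\nabla u|^2}{2\theta}\Big)\Phi\\
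&=\int\big(-2F\,\mathcal Ou-(\mathcal Ou)^2-|D^2u|^2\big)\Phi\\
&=-\int\big((F+\mathcal Ou)^2+S_\e\big)\Phi\ \le\ 0 .
\end{align*}
Fix $t$, take $t_0=t+r^2$, and compare the times $s$ and $t$. We obtain
$$\int_{B_r(x_0)}|\nabla u(\cdot,t)|^2\,dx\le C(n)\,\|\nabla f\|^2_\infty\,r^n(\tau+r^2)^{1/2}$$
for all $x_0$ and $r$. Since $n=m-1$, the Dirichlet growth theorem of Morrey gives (\ref{holder}) for $t=t'$. For $t'>t$ we use in addition $u(x',t')=\E^\e_{x',t'}[u(X_t,t)]$ and $\E^\e_{x',t'}|X_t-x'|^2=2n(t'-t)$.
\end{proof}

\begin{definition}
A family $(\P_z)_{z\in\R^m\times J}$ of laws on $\Omega$ is admissible if it satisfies (B1) with $K_s$ replaced by $\R^m$, the moment bound in (\ref{tail}), and the estimate (\ref{holder}) for all $f\in C_c^\infty(\R^m)$.
\end{definition}

\begin{proposition}\label{tight}
Every sequence of admissible families has a subsequence $(\P^j)$ which converges to an admissible family $\P$, in the sense that $\P^j_{z_j}\to\P_z$ weakly whenever $z_j\to z$. The map $z\mapsto\P_z$ is weakly continuous.
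\end{proposition}

\begin{proof}
For $f\in C_c^\infty$, the functions $P^j_{t,s}f(x)$ are equicontinuous in $(x,t)$ by (\ref{holder}), and in $s$ by the moment bound. Extract a subsequence along which they converge locally uniformly, for a countable dense set of $f$. By the moment bound the limits are given by probability kernels $P_{t,s}$. For the same reason, $P^j_{t,s}f_j\to P_{t,s}f$ locally uniformly whenever the $f_j$ are continuous, uniformly bounded, and converge locally uniformly to $f$.

Let $z_j\to z=(x,t)$. The laws $\P^j_{z_j}$ are tight by the criterion of Kolmogorov. Their marginals at times $t>s_1>\dots>s_k$ are obtained by composing the kernels $P^j$, so they converge to the same composition of the kernels $P$. This identifies the limit $\P_z$ and shows that it is Markov. The two estimates pass to the limit. The same argument, applied to the constant sequence $\P$, gives the continuity.
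\end{proof}

\begin{lemma}\label{closure}
Suppose that the flow is global, and let $\P^j\to\P$ as above. Suppose that we have Radon measures $\lambda^j_t$ on $\R^m$ and Borel matrices $0\le a^j(x,t)\le I$ such that:
\begin{enumerate}[i)]
\item $\lambda^j_t\to\mu_t$ for every $t$;
\item $\int P^j_{t,s}f\,d\lambda^j_t\le\int f\,d\lambda^j_s$ for $s<t$ and $f\ge0$;
\item for every $t$ and $\lambda^j_t$-almost every $x$, $\P^j_{x,t}$ satisfies (B2) with $a^j$ in place of $\Pi$;
\item for every bounded continuous matrix $b(x,t)$ and every $\chi\ge0$ in $C_c(\R^m\times J)$,
$$\limsup_j\iint\chi\,|a^j-b|\,d\lambda^j_t\,dt\le\int\chi\,|\Pi-b|\,d\mu ;$$
\item for $(x,t)\in K$ and $s<t$, the law of $X_s$ under $\P_{x,t}$ is absolutely continuous with respect to $\mu_s$.
\end{enumerate}
Then $(\P_z)_{z\in K}$ is a Brownian motion on the flow.
\end{lemma}

\begin{proof}
By v), $X_s\in K_s$ almost surely for each $s<t$. This holds for all $s$ simultaneously, because the paths are continuous and $K$ is closed. So (B1) and (B3) hold. For (B4), take $f\in C_c$, insert a cut-off in the left side of ii), and pass to the limit.

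For (B2), fix $f\in C_c^\infty$ and $s<r\le t$. Take $\psi\in C_c(\R^m)$ and a continuous $\mathcal F_r$-measurable function $G$ on $\Omega$, both bounded by $1$. For a matrix $b$ put
$$\Psi_b=G\cdot\Big(f(X_s)-f(X_r)-\int_s^rb(X_q,q):D^2f(X_q)\,dq\Big).$$
Choose $\chi\in C_c(\R^m\times J)$ with $\chi\ge|D^2f|\1_{[s,r]}$. By iii) and ii),
$$\Big|\int\psi(x)\,\E^j_{x,t}[\Psi_b]\,d\lambda^j_t(x)\Big|\le\iint\chi\,|a^j-b|\,d\lambda^j_q\,dq .$$
For bounded continuous $b$ we can let $j\to\infty$. We then replace $b$ by $\Pi$, and estimate the error with (B4). This gives
$$\Big|\int\psi(x)\,\E_{x,t}[\Psi_\Pi]\,d\mu_t(x)\Big|\le2\int\chi\,|\Pi-b|\,d\mu ,$$
and the right side can be made arbitrarily small. Countably many choices of $f,s,r,G$ suffice to test (B2). So for every $t$, (B2) holds for $\mu_t$-almost every $x$.

Finally let $(x,t)\in K$ be arbitrary. By v) and the Markov property, the process in (B2) is a martingale for $s\le t'$, for every $t'<t$. It remains to let $t'\uparrow t$.
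\end{proof}

\section{Interaction of the tangent planes}

The aim of this section is to show that $\varphi_\e$ almost solves $\cL\varphi=0$ on the flow. The error comes from pairs of nearby points with different tangent planes. We first bound the total amount of such pairs. We then compare the error with this amount, by a commutator estimate in the spirit of DiPerna and Lions \cite{DL}.

For a bounded Borel function $g$, define (the time $t$ is omitted on the right)
\begin{align*}
I_\e(x,t)&=\iint\eta_\e(x-y)\eta_\e(x-y')\,|N(y)-N(y')|^2\,d\mu_t(y)\,d\mu_t(y'),\\
I_\e[g](x,t)&=\iint\eta_\e(x-y)\eta_\e(x-y')\,|N(y)-N(y')|^2\big(g(y)-g(y')\big)^2\,d\mu_t(y)\,d\mu_t(y').
\end{align*}
Since $|N-N'|^2=2n-2\,\Pi:\Pi'$, we have $I_\e=2(n\rho_\e^2-|T_\e|^2)$.

\begin{remark}
The area bound alone gives $\int_{Q_1}I_\e\le C/\e$. The next lemma gains the factor $\e$ by compensated compactness \cite{Tartar}: the quadratic form $\frac1n(\tr T)^2-|T|^2$ is nonpositive on symmetric matrices such that $T\xi\cdot\xi=0$ for some $\xi\ne0$. A related principle for divergence-free positive tensors is the compensated integrability of Serre \cite{Serre}.
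\end{remark}

\begin{lemma}\label{inter}
If $Q_{4r}(z)\subset B\times J$ and $\e\le r$, then
$$\int_{Q_r(z)}I_\e\,dx\,dt\le C(n)\,\Lambda^2\,r^{n+1}.$$
\end{lemma}

\begin{proof}
By scaling we take $z=0$ and $r=1$. By (\ref{linear}), the distribution
$$\mathcal D=-\partial_t\mu-\dv\dv(\Pi\mu)$$
is a measure, and $\mathcal D\ge|H|^2\mu$. Testing it with a cut-off gives $\mathcal D(Q_3)\le C\Lambda$. Hence also $\int_{Q_3}|H|\,d\mu\le C\Lambda$.

Take $\zeta\in C_c^\infty(Q_2)$ with $0\le\zeta\le1$ and $\zeta=1$ on $Q_1$. Put $\sigma=\zeta\rho_\e$ and $F=\zeta T_\e$, so that $\tr F=n\sigma$. By (\ref{first}) we have $\dv T_\e=\eta_\e*(H\mu_t)$. Therefore
$$R:=\partial_t\sigma+\dv\dv F=-\zeta\,\eta_\e*\mathcal D+\rho_\e\partial_t\zeta+2\nabla\zeta\cdot\eta_\e*(H\mu)+D^2\zeta:T_\e$$
is a measure of total variation at most $C\Lambda$.

Let $h=\Gamma*\sigma$, where $\Gamma$ is the fundamental solution of $-\Delta$ in $\R^m$. It is a multiple of $|x|^{1-n}$, or of $\log|x|$ if $n=1$. The measure $\sigma\,dx$ is carried by $B_2$ and gives mass at most $\Lambda\varrho^n$ to every ball of radius $\varrho$. It follows that $|h|\le C\Lambda$ on $B_2$.

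We must bound $\iint(n\sigma^2-|F|^2)=\frac12\iint\zeta^2I_\e$. A convolution in time preserves the relations between $\sigma,F,R,h$ and the bounds on $R$ and $h$, and it approximates $\sigma$ and $F$ in $L^2$. So we may suppose that $\sigma$, $F$ and $R$ are smooth with compact support.

Take the unitary Fourier transform in $x$, and put $\alpha=\hat F\xi\cdot\xi/|\xi|^2$. The block of $\hat F$ on the $n$-dimensional space $\xi^\perp$ has trace $n\hat\sigma-\alpha$. Hence
$$|\hat F|^2\ge\tfrac1n|n\hat\sigma-\alpha|^2\ge n|\hat\sigma|^2-2\,\mathrm{Re}(\hat\sigma\overline\alpha).$$
The Fourier transform of $D^2h$ is $-\hat\sigma\,\xi\otimes\xi/|\xi|^2$. So at each time,
$$\int(n\sigma^2-|F|^2)\le-2\int D^2h:F=-2\int h\,\dv\dv F=\frac d{dt}\int h\sigma-2\int hR .$$
We integrate over all times. The first term disappears, and the second gives at most $C\Lambda^2$.
\end{proof}

\begin{lemma}\label{comm}
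Let $\varphi_\e$ be as in (\ref{ue}), and let $g$ be a bounded Borel function. Then
$$\Big|\int_s^t\!\!\int g\,\cL\varphi_\e\,d\mu_r\,dr\Big|^2\le\|\nabla f\|_{L^2}^2\int_s^t\Big(\int I_\e[g]\,dx+4\e\int g^2d\mu_r\Big)dr .$$
\end{lemma}

\begin{proof}
At almost every time $r$, the equation of $u_\e$ gives
$$\cL\varphi_\e(y)=\int\eta_\e(x-y)\,\big(N(y)-N_\e(x)\big):D^2u_\e(x)\,dx .$$
So $\int g\,\cL\varphi_\e\,d\mu_r=\int c(x)\,dx$, where, with $A=D^2u_\e(x)$,
$$c(x)=\int\eta_\e(x-y)\,g(y)\,\big(N(y)-N_\e(x)\big):A\ d\mu_r(y).$$

Fix $x$. Take the image of $\eta_\e(x-\cdot)\mu_r$ by the map $(g,N)$, and add a mass $\e/m$ at each of the points $(0,e_i\otimes e_i)$, where $(e_i)$ is the canonical basis. The total mass is $M=\rho_\e+\e$. Let $(g,N)$ and $(g',N')$ now denote two independent random variables whose law is this measure divided by $M$. Then $\E N=N_\e(x)$. With $b=N:A$ and $b'=N':A$, we get
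$$c(x)=M\,\mathrm{Cov}(g,b)=\tfrac M2\,\E\big[(g-g')(b-b')\big].$$

Put $W=A-bN$ and $W'=A-b'N'$. Since $|N|=1$, we have $W:N=0$ and
$$\E|W|^2=|A|^2-\E b^2\le|A|^2-(\E b)^2=S_\e(x).$$
On the other hand,
$$(W+W'):(N-N')=(1+N:N')(b-b'),\qquad N:N'\ge0 .$$
Hence $|b-b'|\le|N-N'|\,(|W|+|W'|)$. By the Cauchy--Schwarz inequality,
$$c(x)^2\le S_\e\,M^2\,\E\big[(g-g')^2|N-N'|^2\big]\le S_\e\,\big(I_\e[g]+4\e\,\eta_\e*(g^2\mu_r)\big).$$
The last term accounts for the added masses, using $|N-N'|^2\le2$. We conclude by integrating $|c|$ in $x$ and $r$, with Cauchy--Schwarz and (\ref{slack}).
\end{proof}

\begin{proposition}\label{key}
Let $s<t$ be in $J$, and let $g_\e$ be Borel functions on $K\cap(B\times[s,t])$ such that $|g_\e(x,r)|\le Ce^{-|x|}$. If $B\ne\R^m$, suppose that they vanish for $x$ outside a fixed compact subset of $B$. Suppose that there is a closed negligible set $Z$ with the following property: each point of their domain which is not in $Z$ either is regular, or has a neighbourhood in which the family $(g_\e)$ is uniformly equicontinuous. Then
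$$\lim_{\e\to0}\int_s^t\!\!\int g_\e\,\cL\varphi_\e\,d\mu_r\,dr=0 .$$
\end{proposition}

\begin{proof}
By Lemma \ref{comm} it suffices to show that $\int_s^t\!\int I_\e[g_\e]\to0$. We have $I_\e[g_\e]\le Ce^{-2|x|}I_\e$. If $B=\R^m$, Lemma \ref{inter} with a fixed radius shows that the contribution of $\{|x|>R\}$ tends to $0$ as $R\to\infty$, uniformly for small $\e$. So in both cases it is enough to integrate over a compact set $\mathcal Q\subset B\times[s,t]$.

Let $\delta>0$ be small. Cover $Z\cap\mathcal Q$ by finitely many cylinders $Q_{r_j}(z_j)$ which meet it, with $\sum r_j^{n+1}<\delta$. By Lemma \ref{inter}, they contribute at most $C\delta$ as soon as $\e\le\min r_j$.

The rest of $\mathcal Q$ is compact, and each of its points has a neighbourhood whose contribution tends to $0$. There are three cases.
\begin{itemize}
\item Near a point which is not in $K$, we have $I_\e=0$ for small $\e$.
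\item Near a point of equicontinuity, we have $I_\e[g_\e]\le o(1)\,I_\e$, and Lemma \ref{inter} applies.
\item Near a regular point, $|N(y)-N(y')|\le C|y-y'|$ almost everywhere. Since $\rho_\e\le C/\e$, we get $I_\e\le C\e^2\rho_\e^2\le C\e\rho_\e$.
\end{itemize}
Hence $\limsup_\e\int_{\mathcal Q}I_\e[g_\e]\le C\delta$, and $\delta$ is arbitrary.
\end{proof}

\section{Existence and uniqueness in law}

In this section the flow is global. We first show that every limit of the regularized diffusions is a Brownian motion. We then compare an arbitrary Brownian motion with the regularized ones.

\begin{proposition}\label{exist}
Let $\P$ be a limit of the families $\P^\e$ along a sequence $\e\to0$, as in Proposition \ref{tight}. Then $(\P_z)_{z\in K}$ is a Brownian motion, and for $z=(x_0,t_0)\in K$ and $s<t_0$,
\begin{equation}\label{gauss}
\Theta(z)\,\P_z(X_s\in dy)\le\Phi_z(y,s)\,\mu_s(dy).
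\end{equation}
\end{proposition}

\begin{proof}
Let $f\ge0$ be in $C_c^\infty$. Along the sequence, $\varphi_\e$ converges boundedly and locally uniformly to the continuous function $u(x,t)=P_{t,s}f(x)$. Let $s<t<t_0$. Apply (\ref{huisken}) to $w=\varphi_\e$, and Proposition \ref{key} to $g_\e=\Phi_z$ and $Z=\emptyset$. We get
$$\int u\,\Phi_z\,d\mu_t\le\int f\,\Phi_z\,d\mu_s .$$
As $t\uparrow t_0$ the left side tends to $\Theta(z)u(z)$. This proves (\ref{gauss}).

We now apply Lemma \ref{closure} with the matrices $a_\e$ and the measures $\lambda^\e_t=(\rho_\e+\e)\,dx$. Conditions i) and iii) are clear, and v) follows from (\ref{gauss}) and (F3). For ii), the definition of $a_\e$ gives
$$\int\cL\varphi_\e\,d\mu_t=\int(\rho_\e\,\partial_tu_\e-T_\e:D^2u_\e)\,dx=-\e\,\frac d{dt}\int u_\e\,dx .$$
So (\ref{linear}) shows that $\int u_\e\,d\lambda^\e_t$ is nonincreasing in $t$. Finally iv) follows from
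$$(\rho_\e+\e)\,|a_\e-b|(x,t)\le\int\eta_\e(x-y)\,|\Pi(y,t)-b(x,t)|\,d\mu_t(y)+C\e. \qedhere$$
\end{proof}

\begin{proposition}\label{unique}
Let $(\P_z)_{z\in K}$ be any Brownian motion on the flow. Let $f\in C_c^\infty$, and let $\varphi_\e$ be as in (\ref{ue}). Then for all $(x,t)\in K$ with $t>s$,
$$P_{t,s}f(x)=\lim_{\e\to0}\varphi_\e(x,t).$$
\end{proposition}

\begin{proof}
Put $v(x,r)=P_{r,s}f(x)$ for $(x,r)\in K$ and $r\ge s$. By (B3) this function is continuous. By (B2) and (\ref{tail}) we have $|v|\le Ce^{-|x|}$ on bounded time intervals. Let
$$w=v-\varphi_\e,\qquad \mathcal E(r)=\int w^2\,d\mu_r .$$

Let $s\le r<r'$ and $x\in K_{r'}$. Under $\P_{x,r'}$, the process $v(X_q,q)$, $s\le q\le r'$, is a continuous martingale by (B1). By (B2) and the It\^o formula,
$$w(X_q,q)-\int_q^{r'}\cL\varphi_\e(X_p,p)\,dp$$
is then a bounded continuous martingale. We apply the It\^o formula to $w^2$ and drop the quadratic variation:
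$$w^2(x,r')\le\E_{x,r'}\big[w^2(X_r,r)\big]-2\,\E_{x,r'}\int_r^{r'}(w\,\cL\varphi_\e)(X_q,q)\,dq .$$
Let $\mu_{r',q}=\int\P_{x,r'}(X_q\in\cdot)\,d\mu_{r'}(x)$. By (B4), $\mu_{r',q}\le\mu_q$. Integrating in $x$, we obtain
\begin{equation}\label{step}
\mathcal E(r')\le\mathcal E(r)-2\int_r^{r'}\!\!\int w\,\cL\varphi_\e\,d\mu_{r',q}\,dq .
\end{equation}

We claim that, except for countably many $q$, $\mu_{r',q}\to\mu_q$ locally in total variation as $r'\downarrow q$. Let $\chi\ge0$ be in $C_c^\infty$. By (\ref{linear}), the function $\int\chi\,d\mu_q-Cq$ is nonincreasing for some $C$. So $q\mapsto\mu_q$ is continuous outside a countable set. Moreover $P_{r',q}\chi\ge(\chi-C\sqrt{r'-q})_+$. At a point of continuity we thus get $\liminf\int\chi\,d\mu_{r',q}\ge\int\chi\,d\mu_q$. Since $\mu_q-\mu_{r',q}\ge0$, the claim follows.

Now sum (\ref{step}) over a subdivision of $[s,t]$, and let the mesh tend to $0$, with $\e$ fixed. The function $w\,\cL\varphi_\e$ is bounded by $C_\e e^{-|x|}$. By dominated convergence,
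$$\mathcal E(t)\le\int(f-\eta_\e*f)^2d\mu_s-2\int_s^t\!\!\int(v-\varphi_\e)\,\cL\varphi_\e\,d\mu_q\,dq .$$
By (\ref{holder}), the functions $g_\e=v-\varphi_\e$ are uniformly equicontinuous on compact sets. So by Proposition \ref{key} the right side tends to $0$ with $\e$. Thus $\varphi_\e\to v$ in $L^2(\mu_t)$, for every $t>s$. By equicontinuity, the convergence holds at every point of $K$ with $t>s$.
\end{proof}

\begin{theorem}\label{main}
Every global integral Brakke flow of hypersurfaces of $\R^{n+1}$, $n\ge1$, carries exactly one Brownian motion. It has the following properties.
\begin{enumerate}[i)]
\item The Gaussian bound (\ref{gauss}) holds for every $z\in K$.
\item The H\"older estimate (\ref{holder}) holds on $K$, with a constant which depends only on $n$.
\item Let $\mu^j$ and $\mu$ be global flows on $J$ with the same $\Lambda$, such that $\mu^j_t\to\mu_t$ for every $t$. If $z_j\in K^j$ and $z_j\to z\in\R^m\times J$, then $z\in K$ and $\P^j_{z_j}\to\P_z$ weakly.
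\end{enumerate}
\end{theorem}

\begin{proof}
Existence, i) and ii) follow from Lemma \ref{cordes} and Propositions \ref{tight} and \ref{exist}. Proposition \ref{unique} determines the transitions, hence the laws.

We prove iii). Each $\P^j$ is the restriction to $K^j$ of an admissible family. Let $\tilde\P$ be a limit of a subsequence of these families. By uniqueness, it suffices to show that $z\in K$ and that $\tilde\P$ is a Brownian motion on $K$. We use Lemma \ref{closure} with $\lambda^j_t=\mu^j_t$ and $a^j=\Pi^j$. Its conditions i), ii) and iii) hold.

If $z'$ is a limit of points of $K^j$, then (\ref{gauss}) and (F3) give $\tilde\P_{z'}(X_s\in\cdot)\le\Phi_{z'}\mu_s$. In particular $\Theta(z')\ge1$, so $z'\in K$. Conversely every point of $K$ is such a limit, because $\mu^j\to\mu$. So condition v) holds, and $z\in K$.

For condition iv), put
$$k_j(t)=\Big|\int\chi\,|\Pi^j-b|\,d\mu^j_t-\int\chi\,|\Pi-b|\,d\mu_t\Big|,\qquad h_j(t)=\int_{B_R}|H^j|^2d\mu^j_t ,$$
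where $B_R\times J$ contains the support of $\chi$. The $k_j$ are uniformly bounded. By (\ref{linear}), the $h_j$ are bounded in $L^1_{loc}(J)$.

By the compactness theorem of Allard \cite{Allard}, integral varifolds with locally bounded mass and first variation have a subsequence which converges to an integral varifold. An integral varifold is determined by its weight. So for every $L$ and almost every $t$, we have $k_j(t)\1_{\{h_j(t)\le L\}}\to0$. Hence $\limsup\int k_j\,dt\le C/L$ for every $L$, which gives iv).
\end{proof}

By (\ref{gauss}), the Brownian motion does not depend on the version chosen for $\Pi$.

We now come to processes with no starting point. Let $T\in J$. A \emph{Brownian motion without birth at time $T$} is a continuous Markov process $(X_s)_{s\in J,\,s<T}$ with $X_s\in K_s$ and with the transitions $P_{r,s}$ of Theorem \ref{main}.

\begin{theorem}\label{birth}
For a Brownian motion without birth at time $T$, the limit $X_T=\lim_{s\uparrow T}X_s$ exists almost surely and belongs to $K_T$. If $\pi$ is the law of $X_T$, the law of the process is $\int\P_{x,T}\,\pi(dx)$.

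In particular, exactly one such law is issued from each point of $K_T$, singular or not. The Brownian motion without birth at time $T$ exists and is unique in law if and only if $K_T$ is a single point.
\end{theorem}

\begin{proof}
The increments satisfy the moment bound in (\ref{tail}). By the criterion of Kolmogorov the paths are uniformly continuous on $[s,T[$. So $X_T$ exists, and it lies in $K_T$ because $K$ is closed.

Let $G$ be a bounded continuous function of $(X_q)_{q\le s}$, with $s<T$. For $s<r<T$ we have $\E[G]=\E\big[\E_{X_r,r}[G]\big]$. As $r\uparrow T$, this tends to $\E\big[\E_{X_T,T}[G]\big]$ by (B3). Conversely, every mixture of the laws $\P_{x,T}$ is a Brownian motion without birth.
\end{proof}

For a strictly convex hypersurface and its explosion time $T$, the set $K_T$ is a point \cite{Hui84}, and we recover the theorem of \cite{Cou}. The stationary Brownian motion on the sphere, which appears there, has an analogue at every singular point.

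Recall \cite{Ilm94,Whi97} that the parabolic dilations of the flow around $z\in K$, by factors $\ell_j\to\infty$, converge along a subsequence to a global flow $\mu'$, called a tangent flow. For $s<0$ it is invariant under parabolic dilations, and $\int\Phi_0\,d\mu'_s=\Theta(z)$.

\begin{corollary}
Let $z=(x,T)\in K$. Along this subsequence, the processes $\ell_j(X_{T+s/\ell_j^2}-x)$, $s\le0$, converge in law under $\P_z$ to the Brownian motion $X'$ of the tangent flow issued from the origin. The process $e^{-\tau/2}X'_{-e^\tau}$, $\tau\in\R$, is stationary, and its law at each time is
$$\Theta(z)^{-1}(4\pi)^{-n/2}e^{-|y|^2/4}\,\mu'_{-1}(dy).$$
\end{corollary}

\begin{proof}
The convergence is Theorem \ref{main} iii), applied on bounded time intervals. By uniqueness, the transitions of $\mu'$ at negative times are invariant under parabolic dilations. By Theorem \ref{birth}, so is the law of $X'$. Finally (\ref{gauss}) is an equality for $X'$, because its two sides have the same mass.
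\end{proof}

\section{Strong maximum principle, and small singular sets}

So far we have used Proposition \ref{key} with $Z=\emptyset$. We now allow a negligible set. It will first be the intersection of two flows, and then the singular set of one flow.

\begin{remark}
Ilmanen \cite{Ilm96} proved that two stationary integral varifolds of codimension one are disjoint if their supports meet in a set of $\cH^{n-2}$-measure zero. Wickramasekera \cite{Wic} obtained the sharp condition, with $\cH^{n-1}$, as a consequence of his regularity theory for stable varifolds. For flows, the strong maximum principle of \cite{CHHW} assumes that one of the two flows is smooth. The avoidance principle \cite{Ilm94} and the local estimates of \cite{CM} concern flows which are disjoint to begin with. Lee and Payne \cite{LP} study the size of the intersection of two smooth flows, and of a smooth flow with certain weak solutions, and they raise the case of two weak solutions.

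The next theorem is local and applies to two arbitrary flows. The idea is that a Brownian motion cannot change flow through a negligible set, so the one issued from a common point would have to live on both flows.
\end{remark}

\begin{theorem}\label{smp}
Let $\mu^1$ and $\mu^2$ be integral Brakke flows of hypersurfaces in $U\times J$, with supports $K^1$ and $K^2$. If $(x_0,t_0)\in K^1\cap K^2$, then for every $r>0$,
$$\cH^{n+1}_{par}\Big(K^1\cap K^2\cap\big(B_r(x_0)\times\,]t_0-r^2,t_0[\big)\Big)>0 .$$
\end{theorem}

\begin{proof}
Suppose not. After a translation and a dilation, we may assume that $(x_0,t_0)=(0,0)$, that $\overline B_4\times[-1,0]\subset U\times J$, and that $Z=K^1\cap K^2\cap(B_4\times\,]-1,0[)$ is negligible.

For almost every $t\in\,]-1,0[$, the set $Z_t$ has measure zero for $\mu^1_t$ and $\mu^2_t$, so these two measures are mutually singular in $B_4$. Hence $\mu=\mu^1+\mu^2$ is a flow in $B_4\times\,]-1,0[$, with support $K^1\cup K^2$, and $\mu^i=\1_{K^i}\mu$. By (F2) we can apply Sections 2 and 3 to $\mu$, with $B=B_3$ and the time interval $]-1,0[$.

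Let $\Phi=\Phi_{(0,0)}$, and take $\zeta\in C_c^\infty(B_2)$ with $\zeta=1$ on $B_1$. Put $c_1=0$ and $c_2=1$. Let $s\in\,]-1,0[$ be a time at which the two measures are mutually singular. We can then choose $f\in C_c^\infty$ with $0\le f\le1$ and
$$\sum_{i=1,2}\int\zeta^2(f-c_i)^2\,\Phi\,d\mu^i_s\le\frac14 .$$
Define $\varphi_\e$ by (\ref{ue}), so that $0\le\varphi_\e\le1$. By (\ref{holder}), a subsequence converges locally uniformly to a function $u$ which extends continuously to $\R^m\times[s,0]$.

With $v=\varphi_\e-c_i$ we have
\begin{align*}
\cL(\zeta^2v^2)&=2\zeta^2v\,\cL\varphi_\e-2\zeta^2|\Pi\nabla v|^2-8\zeta v\,\nabla\zeta\cdot\Pi\nabla v-v^2\,\Pi:D^2\zeta^2\\
&\le2\zeta^2v\,\cL\varphi_\e+C\,\1_{B_2\setminus B_1}.
\end{align*}
Let $s<t<0$, and apply (\ref{huisken}) to the flow $\mu^i$ and to $w=\zeta^2v^2$. The functions $g_\e=2\zeta^2v\,\Phi\,\1_{K^i}$ satisfy the hypotheses of Proposition \ref{key}, because $\1_{K^i}$ is locally constant on $(K^1\cup K^2)\setminus Z$. Moreover $\Phi$ is bounded outside $B_1$. Letting $\e\to0$, we obtain
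$$\sum_{i=1,2}\int\zeta^2(u-c_i)^2\,\Phi\,d\mu^i_t\le\frac14+C|s| ,$$
where $C$ does not depend on $s$, $t$ or $f$.

Now let $t\uparrow0$. Both Gaussian densities at the origin are at least $1$, so
$$\frac12\le u(0,0)^2+\big(1-u(0,0)\big)^2\le\frac14+C|s| .$$
This is false when $s$ is close to $0$.
\end{proof}

\begin{remark}
The exponent $n+1$ is sharp, as two transverse hyperplanes show. A stationary integral varifold is a constant flow, and $E\times J$ is negligible when $\cH^{n-1}(E)=0$. So Theorem \ref{smp} contains the Euclidean case of the theorem of Wickramasekera, with a proof which does not go through stable hypersurfaces.
\end{remark}

Next we show that, when the singular set is negligible, the set $K$ alone determines the process. No Markov property and no condition such as (B3) or (B4) is needed. Call \emph{$n$-martingale} a continuous martingale in $\R^m$ such that $d\langle X\rangle_s=2a_s\,|ds|$, where $0\le a_s\le I$ and $\tr a_s=n$.

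\begin{theorem}\label{control}
Consider a global flow whose singular set is negligible, and let $(x,t)\in K$. Every $n$-martingale $(X_s)_{s\in J,\,s\le t}$ such that $X_t=x$, and $X_s\in K_s$ for all $s$, has the law $\P_{x,t}$.
\end{theorem}

\begin{proof}
We first bound the law of $X_s$. Let $G(y,\tau)=\tau^{-n/2}e^{-|y|^2/4\tau}$. If $0\le a\le I$ and $\tr a=n$, then
$$\partial_\tau G-a:D^2G=\frac{|y|^2-ay\cdot y}{4\tau^2}\,G\ge0 .$$
So $G(X_q-y,\,q-s+\varrho^2)$, $s\le q\le t$, is a supermartingale. This gives, for all $y$ and $\varrho>0$,
$$\P\big(X_s\in B_\varrho(y)\big)\le C\varrho^n\,G(x-y,\,t-s+\varrho^2).$$
By the definition of the Hausdorff measure, the law of $X_s$ is at most $CG(x-\cdot,t-s)\,\cH^n$. For almost every $s$, the singular part of $K_s$ is $\cH^n$-null. On the regular part we have $\cH^n\le\mu_s$. So for almost every $s$, the point $(X_s,s)$ is almost surely regular, and
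$$\P(X_s\in dy)=g(y,s)\,\mu_s(dy),\qquad 0\le g(y,s)\le C\,G(x-y,t-s).$$

Near a regular point, choose a smooth function $\psi$ with compact support, which vanishes on $K$ and whose space gradient is nonzero at this point. Then $\psi(X_s,s)=0$ for all $s$. Its quadratic variation is zero, so $a_s\nabla\psi\cdot\nabla\psi=0$ for almost every $s$. Countably many such functions cover the regular set. Hence $a_s\nu=0$, and since $a_s\le I$ has trace $n$, we get $a_s=\Pi(X_s,s)$ for almost every $s$.

Let $s<t'<t$ and $f\in C_c^\infty$. By the It\^o formula,
$$\E[\varphi_\e(X_{t'},t')]-\E[\varphi_\e(X_s,s)]=\int_s^{t'}\!\!\int g\,\cL\varphi_\e\,d\mu_q\,dq .$$
The right side tends to $0$ by Proposition \ref{key}, with $Z$ the singular set. By Proposition \ref{unique} we get $\E[f(X_s)]=\E[P_{t',s}f(X_{t'})]$. As $t'\uparrow t$, this tends to $P_{t,s}f(x)$.

Finally, let $s<r<t$. Given $\mathcal F_r$, the process $(X_q)_{q\le r}$ is almost surely an $n$-martingale which starts from $X_r$ and stays in $K$. So $\E[f(X_s)\,|\,\mathcal F_r]=P_{r,s}f(X_r)$, and this determines the law.
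\end{proof}

\begin{remark}
In the stochastic target problem of Soner and Touzi \cite{ST}, one chooses projections $a_s$ of rank $n$ so that the martingale ends on the initial hypersurface. A martingale which succeeds stays in the level set flow. Suppose that this flow is the support of a Brakke flow with negligible singular set. Then Theorem \ref{control} says that the successful martingale is unique in law, from every point and through all singular times. This applies to closed mean convex hypersurfaces in every dimension, since their singular set has parabolic dimension at most $n-1$ \cite{Whi00}. Two crossing hyperplanes show that ``negligible'' cannot be replaced by ``of locally finite $\cH^{n+1}_{par}$-measure''.
\end{remark}

We finish with the conjugate heat equation. On a smooth flow it reads $-\partial_sh+|H|^2h=\Delta h$. On a general flow we write it, in the sense of distributions, as
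\begin{equation}\label{conj}
\partial_s(h\mu_s)+\dv\dv(h\,\Pi\mu_s)=0,\qquad s<T .
\end{equation}
It is solved towards the past, and we impose no condition at time $T$.

\begin{corollary}
Consider a global flow whose singular set is negligible, and let $T\in J$. The weakly continuous families of probability measures $h\mu_s$, $s<T$, which solve (\ref{conj}) are exactly the families
$$h\mu_s=\int\P_{x,T}(X_s\in\cdot)\,\pi(dx),$$
where $\pi$ is a probability measure on $K_T$. The solution determines $\pi$. In particular, if the flow disappears at a single point at time $T$, there is exactly one such solution, however many singular times precede $T$.
\end{corollary}

\begin{proof}
Each $\pi$ gives a solution, by (B2) and (\ref{gauss}), and $\pi$ is its weak limit as $s\uparrow T$.

Conversely, take a solution. We use the superposition principle \cite[Theorem 2.6]{Figalli}: a weakly continuous family of probability measures which solves a Fokker--Planck equation with bounded Borel coefficients is the family of marginals of a solution of the corresponding martingale problem. So on each compact interval $[s_0,r]$ with $r<T$, the measures $h\mu_s$ are the marginals of a process which, given its starting point, is an $n$-martingale. This process stays in $K$.

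By Theorem \ref{control}, $h\mu_s$ is the image of $h\mu_r$ by the kernel $P_{r,s}$, for all $s<r<T$. By the extension theorem of Kolmogorov, these measures are the marginals of a Brownian motion without birth at time $T$. We conclude with Theorem \ref{birth}.
\end{proof}

\end{document}
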